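\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[Free actions of simple groups of bounded rank]
{Free actions of simple groups of bounded rank on handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

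\begin{abstract}
The orientation-preserving free actions of a finite group $G$ on the
handlebody of genus $1+|G|(n-1)$ are classified by the Nielsen classes of
generating $n$-vectors of $G$. We prove that for all but finitely many
simple groups of Lie type of any given rank, there is only one class for
every $n\geq4$. The characteristic is arbitrary. Wiegold's conjecture
predicts the same for $n=3$, a case that we do not settle. The main tool is
a restriction on families of representations that are invariant under a
mapping class group. It holds over every field, and comes from harmonic
maps to buildings.
\end{abstract}

\maketitle

\section*{Introduction}

McCullough and Wanderley \cite{MW} identified the equivalence classes of
free actions of a finite group on a handlebody with Nielsen classes of
generating vectors, and asked whether the action is unique in every genus
above the minimal one. For solvable groups this follows from a theorem of
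Dunwoody \cite{Du}. For simple groups it is Wiegold's conjecture, which says
that all generating $n$-vectors are Nielsen equivalent when $n\geq3$.

The conjecture was proved for $\PSL(2,p)$ by Gilman \cite{Gi}, for
$\PSL(2,2^m)$ and the Suzuki groups by Evans \cite{Ev}, and for
$\PSL(2,3^p)$ in \cite{MW}, where $p$ is prime. Garion \cite{Ga} treated all
$\PSL(2,q)$ when $n\geq4$. For groups of Lie type of rank $r$, Avni and
Garion \cite{AG} obtained uniqueness when $n\geq c(r)$, with $c(r)$ at least
exponential in $r$. Analogues for compact and algebraic groups are studied
in \cite{CDM,CV}. Recently Hanany \cite{Ha} showed that for fixed type and
fixed $n\geq 3$, only finitely many Chevalley groups over prime fields are
characteristic quotients of the free group $F_n$.

We show that $c(r)$ can be replaced by $4$, apart from finitely many groups
of each rank. In particular this applies to families of small fixed
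characteristic, such as $\PSL(N,2^m)$ with $N$ fixed and $E_8(3^m)$, where
lifting to characteristic zero is not available.

Several ideas are adapted from earlier work. Section~\ref{sec:energy} gives a
version of Toledo's theorem on plurisubharmonicity of energy \cite{To}, using
the Bochner formula as in Gromov and Schoen \cite{GS}. The volume inequality
of section~\ref{sec:volume} is modeled on Berndtsson's positivity theorem
\cite{Be}. It leads in section~\ref{sec:families} to a nonlinear analogue of
the theorem of Boggi, Putman and Salter \cite{BPS} on the homology carried
by pairs of pants, with a class in $K_2$ in the role of Goldman's symplectic
form. Degenerations of a punctured sphere are also used in \cite{Ha}.
Section~\ref{sec:factors} contains a dimension count in the spirit of
Formanek and Procesi \cite{FP}, and a variant of Whitehead's lemma.
Section~\ref{sec:finite} passes to finite groups by the theorem of Larsen and
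Pink, as in \cite{AG}, and section~\ref{sec:questions} lists what remains.

\section{Statement of results}\label{sec:results}

An \emph{action} is a free orientation-preserving action on an orientable
$3$-dimensional handlebody. Two actions of $G$ are \emph{equivalent} if a
homeomorphism conjugates one to the other. A generating $n$-vector of $G$ is
the same as a surjection from $F=F_n$ to $G$, and two are \emph{Nielsen
equivalent} if they differ by an automorphism of $F$. By
\cite[Theorem~2.3]{MW}, the Nielsen classes correspond to the equivalence
classes of actions in genus $1+|G|(n-1)$.

\begin{theorem}\label{thm:main}
For each $r$ there is a number $C(r)$ such that if $G$ is a finite simple
group of Lie type of rank at most $r$ and order at least $C(r)$, and
$n\geq4$, then any two generating $n$-vectors of $G$ are Nielsen equivalent.
\end{theorem}

\begin{corollary}
For such a group, any two actions on a handlebody of genus at least
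$1+3|G|$ are equivalent.
\end{corollary}

The only smaller genera in which these groups act are $1+|G|$ and $1+2|G|$.
Our proof gives no value for $C(r)$.

Theorem~\ref{thm:main} will follow from a statement about algebraic groups.
Let $\Omega$ be an algebraically closed field, which we enlarge when
convenient, and let $\Bbbk$ be the algebraic closure of its prime field. Let
$\G$ be a simple algebraic group of adjoint type over $\Bbbk$. Topological
terms applied to varieties refer to the Zariski topology.

\begin{theorem}\label{thm:algebraic}
Let $n\geq4$, and let $\N$ be a proper closed subset of $\G\times\G$, defined
over $\Bbbk$ and invariant under simultaneous conjugation. If
$\rho\colon F_n\to\G(\Omega)$ has dense image, then some free factor $A$ of
rank $n-1$ has $\rho(A)\times\rho(A)\not\subset\N$.
\end{theorem}

\section{Energy of actions on norms}\label{sec:energy}

Valuations are real valued and trivial on the field of constants. A
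\emph{norm} on a finite-dimensional space $V$ over a valued field will mean
the logarithm of an ultrametric norm with an orthogonal basis. We use the
following standard facts (see \cite{BE}). Two norms have a common orthogonal
basis, and the $\ell^2$ and $\ell^\infty$ lengths of their difference on it
define metrics $d$ and $d_\infty$. The completion $\B(V)$ is CAT(0) for $d$,
and $d_\infty$ is convex along pairs of geodesics. Extension of scalars is
isometric, and $\B(V)\to\B(V')\times\B(V/V')$ is $1$-Lipschitz for each
subspace $V'$. Norms that agree on a subspace of codimension $j$ satisfy
$d^2\leq2j\,d_\infty^2$.

Let $\Sigma$ be the sphere $(\mathbb R^2/\Z^2)/\pm1$, punctured at a finite
set containing the four cone points. Each $\tau$ in the upper half-plane gives
it a flat structure, that of $\mathbb C/(\Z+\tau\Z)$. Suppose that
$\pi_1(\Sigma)$ acts on a complete CAT(0) space, the peripheral elements
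having finite order. A \emph{test map} is a locally Lipschitz equivariant
map from the universal cover which is locally constant near the punctures.
Let $E(\tau)$ be the infimum of the energies $E_\tau(f)$ of test maps
\cite{KS}. By quasiconformal invariance, it is locally Lipschitz in $\tau$.
Since points have capacity zero, it is unchanged by adding a puncture with
trivial monodromy.

\begin{lemma}\label{lem:discrete}
Fix $\tau$, $\epsilon>0$ and $M$, and consider actions whose peripheral
elements have order dividing $M$. Given finitely many of these, there is a
function $Q$ of a finite tuple of points $(y_a)$, which is a monotone norm in
finitely many of the distances $d(y_a,gy_{a'})$, such that:
\begin{enumerate}
\item[(a)] Each given action has a tuple with $Q<\sqrt{E(\tau)}+\epsilon$.
\item[(b)] For every action and tuple there is a test map of energy at most
$Q^2$. It is Lipschitz in the tuple, is constant on fixed neighborhoods of
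the punctures, and sends each compact set into the convex hull of a fixed
finite set of the points $gy_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose nearly minimizing test maps for the given actions, and a compact core
of $\Sigma$ such that they are locally constant outside it and on a collar of
its boundary. Cover the core by flat squares, with a partition of unity
$\theta_\alpha$. Suppose that $f_\alpha$ are Lipschitz maps on lifts of the
squares, which are equivariant up to an error $\eta$ on overlaps, and
constant up to $\eta$ along a full turn of each collar. Their barycenter
with weights $\theta_\alpha$ is equivariant, and its speed in each direction
is at most $\sum\theta_\alpha|df_\alpha|+C\eta$. Across each collar, contract
it geodesically to the barycenter of a peripheral orbit. The result is a test
map $f$ with
\begin{equation}\label{eq:patch}
\sqrt{E_\tau(f)}\leq
\Big(\sum_\alpha\int\theta_\alpha|df_\alpha|^2\Big)^{1/2}+C\eta .
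\end{equation}

Now put a fine grid on each square, assign points $y_a$ to the vertices, and
define $f_\alpha$ by geodesic interpolation, first horizontally and then
vertically. By convexity of the distance, the energy of a cell is at most
half the sum of the squared lengths of its sides. Also $\eta$ is bounded by a
multiple of the largest distance between the values at two vertices that are
within a few mesh lengths, or lie in one turn of a collar. Substituting in
\eqref{eq:patch} defines $Q$ and proves~(b). If the $y_a$ are the values of
one of the chosen maps, then $Q^2$ tends to its energy as the mesh tends to
zero, because Lipschitz maps are metrically differentiable almost everywhere
\cite{Ki}.
\end{proof}

A representation over a valued field acts on $\B(V)$. Its energy is unchanged
by extending the field, as nearest point projection shows. The energy of a
block triangular representation is the sum of the energies of its diagonal
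blocks. One inequality comes from the $1$-Lipschitz map above, and the other
from lemma~\ref{lem:discrete}, after conjugating to make the other blocks
small.

Let $R$ be a finitely generated domain over a field. A \emph{gauge} is a
function
\[ \beta(v)=\max(0,\;c_1\log|f_1|_v,\ldots,c_j\log|f_j|_v),
\qquad f_i\in R,\ c_i\geq0, \]
on the valuations of its fraction field. For a representation
$\rho\colon\pi_1(\Sigma)\to\SL_N(R)$ with peripheral elements of finite
order, write $E(v,\tau)$ for the energy at the valuation $v$.

\begin{lemma}\label{lem:gauge}
On any finite set of valuations, $\sqrt{E(\cdot,\tau)}$ is a limit of gauges.
\end{lemma}

\begin{proof}
Take $Q$ as in lemma~\ref{lem:discrete}. After extending the valued fields,
it is enough to minimize $Q$ over the points $y_a=h_ao$, where $o$ is the
standard norm and $h_a\in\SL_N$. The distance $d(o,ho)$ is a supremum of
nonnegative combinations of the numbers $\log\|\Lambda^jh\|$. So, up to a
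factor close to $1$, $Q$ is the maximum of finitely many nonnegative rational
combinations of the $\log\|\Lambda^j(h_a^{-1}\rho(g)h_{a'})\|$. Using tensor
products and direct sums, we write this maximum as $c\log\|(h_a)\cdot\omega\|$,
where $\omega$ is a vector with entries in $R$ in a representation of a power
of $\SL_N$. By the nonarchimedean Kempf--Ness theorem \cite{Mac}, the infimum
of $\log\|(h_a)\cdot\omega\|$ is the maximum of $\log|I(\omega)|/\deg I$ over
homogeneous generators $I$ of the ring of invariants. Being nonnegative, this
is a gauge.
\end{proof}

\begin{lemma}\label{lem:bochner}
Let $\pi_1(\Sigma)$ act linearly on a space $V$ over a finite field. Let $D$
be a closed round disc in the upper half-plane with center $\tau_0$, and let
$f_\zeta$, $\zeta\in\partial D$, be a Lipschitz family of test maps to $\B(V)$,
constant on fixed neighborhoods of the punctures. For each $p$, extend
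$\zeta\mapsto f_\zeta(p)$ to a harmonic map $\tau\mapsto f_\tau(p)$ on $D$. Then
$E_{\tau_0}(f_{\tau_0})$ is at most the mean of $E_\zeta(f_\zeta)$.
\end{lemma}

\begin{proof}
The distance between two harmonic maps is subharmonic, so the $f_\tau$ are
test maps, and $E_\tau(f_\tau)$ is bounded by the Poisson integral of
$\zeta\mapsto E_\tau(f_\zeta)$. It is also lower semicontinuous. So it suffices
to show that it is subharmonic as a distribution.

The monodromy is finite, so the maps are defined on a closed branched cover
$S$. Near the branch points, where the maps are constant, cut off the Beltrami
coefficients to make them smooth. Then $S\times D$ is a complex surface in
which the fibers of both projections are holomorphic curves. For area forms
$\omega_S$ and $\omega_D$, each $c\,\omega_S+\omega_D$ with $c>0$ is a K\"ahler
form. Let $u$ be the equivariant harmonic map for this metric with boundary
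values $f_\zeta$.

By \cite[Theorem~6.4 and the proof of Theorem~7.2]{GS}, $u$ is locally
Lipschitz, it maps locally into an apartment outside a closed set of
Hausdorff codimension at least $2$, and its second derivatives are locally
square integrable. In an apartment its coordinates $u_j$ are harmonic, so the
forms $i\partial\bar\partial u_j$ are primitive. Thus
$\Theta=\sum i\partial u_j\wedge\bar\partial u_j$ satisfies
$i\partial\bar\partial\Theta=-\sum(i\partial\bar\partial u_j)^2\geq0$. The same
theorem provides cutoff functions $\psi_k$ for the singular set with
$\int|\nabla\nabla u||\nabla\psi_k|\to0$, so this inequality holds for currents
across the singular set. Integrating over $S$ shows that the energy of $u$ on
$S\times\{\tau\}$ is subharmonic.

The map $u$ minimizes $E_D+c^{-1}E_S$, where $E_D$ and $E_S$ are the total
energies in the two directions, while $f$ minimizes $E_D$. Hence
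$E_S(u)\leq E_S(f)$, and strict convexity of $E_D$ gives $u\to f$ in $L^2$ as
$c\to\infty$. By lower semicontinuity, the energy measures in the $S$ direction
converge weakly. The subharmonicity passes to the limit.
\end{proof}

\section{A volume inequality}\label{sec:volume}

Write $\pi_1(\Sigma)=\langle u_0,\ldots,u_n\mid u_0\cdots u_n=1\rangle$. Let
$\St(R)$ be the Steinberg group, with generators $x_{ij}(a)$ and central
subgroup $K_2(R)$ \cite{Mi}. Suppose that $u=g\,t\,v\,g^{-1}$, where $g$ is a
product of elementary matrices, $t$ is diagonal of determinant $1$, and $v$ is
upper unitriangular. Lift $v$ as a word in the $x_{ij}$ with $i<j$, lift $t$ as
a product of the standard elements $h_{i,i+1}$, and lift $g$ arbitrarily. We
call the result a \emph{triangular lift} $\tilde u$.

In this section $R$ is the coordinate ring of a geometrically integral affine
variety $Y$ of dimension $b\geq1$ over a finite field $\F$. We assume that
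$\rho\colon\pi_1(\Sigma)\to\SL_N(R)$ is \emph{liftable}, meaning that the
$\rho(u_i)$ have eigenvalues in $\F$ and have triangular lifts with
$\tilde u_0\cdots\tilde u_n=1$.

For $\xi\in\mathbb R^m$, the Gauss valuation of $\F(s_1,\ldots,s_m)$ has
$\log|s_i|=\xi_i$ and makes the monomials orthogonal. Let $\mathcal O$ be the
ring of Laurent series that converge for all $\xi$ in a given compact convex
set. A homomorphism of $\F$-algebras $R\to M_c(\mathcal O)$ turns $\rho$ into a
representation on $\mathcal O^{cN}$, with an energy $E(\xi,\tau)$.

\begin{lemma}\label{lem:box}
If $\xi(\tau)$ is a real affine function, then $E(\xi(\tau),\tau)$ is
subharmonic.
\end{lemma}

\begin{proof}
Each defining relator of the Steinberg group involves only generators that are
upper triangular for some ordering of the indices. After adding trivial
summands to $\rho$, liftability becomes an identity in the free group on
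finitely many symbols $x_{ij}(a)$: the product of the $\tilde u_i$ and some
conjugates of relators is trivial. Add a puncture to $\Sigma$ for each of these
relators. If we now replace the elements $a$ by \emph{any} endomorphisms of a
vector space, with constants acting as scalars, we obtain a representation of
the new surface group. Its peripheral elements are conjugate to block
triangular matrices with constant scalar diagonal blocks, so their orders
divide a fixed $M$.

For $\nu$ prime to the characteristic, compress each $a\in M_c(\mathcal O)$ to
the $\F$-span of the vectors with exponents in $[0,\nu)^m$. This gives a
representation $\rho_\nu$ on an $\F$-subspace $V_\nu\subset\mathcal O^{cN}$ of
dimension $cN\nu^m$. Let $o_\xi$ denote the monomial norm. Only finitely many
group elements $g$, and only norms at bounded $d_\infty$ distance from $o_\xi$,
will occur below, with bounds independent of $\nu$. A sufficiently close
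approximation of the entries does not change the action of these elements on
these norms, so we may treat the entries as Laurent polynomials. Then
$\rho_\nu(g)$ agrees with $\rho(g)$ on a subspace of $V_\nu$ of codimension
$O(\nu^{m-1})$, and both move $o_\xi$ a bounded $d_\infty$ distance.

Let $y$ and $y'$ be norms, given by weights on two bases over $\F(s)$. Gaussian
elimination gives a common orthogonal basis $e_i$, taken from a finite list as
$\xi$ varies. Scale it so that the standard basis has Laurent polynomial
coordinates. Then $V_\nu$ lies in the span of the vectors $s^\alpha e_i$, with
$\alpha$ in a box of side $\nu+O(1)$. Restriction is $1$-Lipschitz, so the
restrictions of $y$ and $y'$ to $V_\nu$ have distance at most
$(\nu+O(1))^{m/2}d(y,y')$. Together with the previous paragraph, this gives
\begin{equation}\label{eq:restrict}
d\big(y|_{V_\nu},\rho_\nu(g)(y'|_{V_\nu})\big)\leq
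\nu^{m/2}\big(d(y,\rho(g)y')+o(1)\big).
\end{equation}
The distances on the right are continuous in $\xi$, being expressed by
valuations of minors. In particular $E$ is upper semicontinuous, by
lemma~\ref{lem:discrete}.

Let $D$ be a disc with center $\tau_0$, and let $h(\zeta)>E(\xi(\zeta),\zeta)$ be
continuous on $\partial D$. Apply lemma~\ref{lem:discrete} and
\eqref{eq:restrict} on small arcs, and interpolate geodesically where the arcs
overlap. For large $\nu$ we obtain a Lipschitz family of test maps $f_\zeta$ for
$\rho_\nu$, of energy at most $\nu^mh(\zeta)$, which on compact sets stay at
bounded $d_\infty$ distance from $o_{\xi(\zeta)}$. By lemma~\ref{lem:bochner},
$f_{\tau_0}$ has energy at most $\nu^m\bar h$, where $\bar h$ is the mean of $h$.
Since $\tau\mapsto o_{\xi(\tau)}$ is harmonic, the maximum principle keeps
$f_{\tau_0}$ at bounded $d_\infty$ distance from $o_{\xi(\tau_0)}$.

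Let $K$ be the completion of $\F(s)$ at $\xi(\tau_0)$, and let $K'$ be the
closed subfield generated by the $s_i^\nu$. Then $V_\nu\otimes K'=K^{cN}$. On this
$K'$-space, the actions of $\rho_\nu(g)$ and $\rho(g)$ on the values of
$f_{\tau_0}$ differ by $O(\nu^{(m-1)/2})$. By \eqref{eq:patch}, the energy of
$\rho$ as a representation over $K'$ is at most $\nu^m(\bar h+o(1))$. Over an
algebraic closure, this representation is a sum of $\nu^m$ Galois conjugates of
$\rho$, each of energy $E(\xi(\tau_0),\tau_0)$. So
$E(\xi(\tau_0),\tau_0)\leq\bar h$.
\end{proof}

A gauge $\beta$ with rational coefficients corresponds to a semiample
$\Q$-divisor on a normal projective model of $Y$, and sums of gauges correspond
to sums of divisors. Let $\vol(\beta)$ be the top self-intersection of this
divisor. The rational functions with $\log|f|\leq a\beta$ at all valuations form
a space of dimension $\vol(\beta)a^b/b!+o(a^b)$.

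\begin{proposition}\label{prop:volume}
Let $D$ be a relatively compact Lipschitz Jordan domain in the upper
half-plane, and let $I_1,\ldots,I_k$ be disjoint boundary arcs whose total
harmonic measure from $\tau_0\in D$ exceeds $1/2$. Let $\beta_0,\ldots,\beta_k$ be
rational gauges with $E(\cdot,\tau_0)\geq\beta_0^2$, and
$E(\cdot,\zeta)\leq\beta_i^2$ for $\zeta\in I_i$. Then
$\vol(\beta_0)\leq4\cdot5^b\max_{i\geq1}\vol(\beta_i)$.
\end{proposition}

\begin{proof}
Suppose not. We may take $Y$ normal, and finite over affine space with
coordinates $t_1,\ldots,t_b$. Put $u=\max(0,\log|t_1|,\ldots,\log|t_b|)$ and
$R_l=\{f\in R:\log|f|\leq lu\}$. Every gauge is at most a multiple of $u$. Fix an
integer $\Lambda$ so large that
\begin{equation}\label{eq:small}
4\cdot5^b\vol(\beta_i+u/\Lambda)<\vol(\beta_0)\qquad(i\geq1).
\end{equation}

\emph{Step 1: Resultants.} Extend a norm $\chi$ on $R_{l-1}$ orthogonally to
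$V=R_{l-1}\oplus\langle t_1^l,\ldots,t_b^l\rangle$ by $\chi(t_i^l)=\Lambda l$. Let
$\tr\chi$ be the sum of its values on an orthogonal basis, and put
\[ \psi_\chi(v)=\max_{f\in V}\big(\log|f|_v-\chi(f)\big). \]
A \emph{generic form} for $\chi$ is $\sum s_jf_j$, where $(f_j)$ is an orthogonal
basis and the $s_j$ are new variables with the Gauss valuation
$\log|s_j|=-\chi(f_j)$. Let $Z(\chi)$ be the set of common zeros of $b$
independent generic forms, counted with multiplicity over an algebraically
closed valued field. Each zero defines a valuation on $R$. After solving for the
$t_i^l$, the equations take the form
\begin{equation}\label{eq:zeros}
s_0t_i^l+\sum_js_{ij}f_j=0\qquad(1\leq i\leq b),
\end{equation}
with $f_j\in R_{l-1}$, $\log|s_0|=-\Lambda l$ and $\log|s_{ij}|=-\chi(f_j)$. So the
coordinates of the zeros are integral over the ring of Laurent polynomials in
the variables $s$.

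Let $J(\chi_0,\ldots,\chi_b)$ be $\log|\operatorname{Res}|$ for independent generic
forms, where $\operatorname{Res}$ is the Chow form, and put
$J(\chi)=J(\chi,\ldots,\chi)$. Poisson's product formula gives
\begin{equation}\label{eq:poisson}
\sum_{z\in Z(\chi)}\psi_{\chi'}(z)=J(\chi',\chi,\ldots,\chi)+c_0,
\end{equation}
where $c_0$ is independent of the norms. For norms with values $O(l)$ we claim
that
\begin{gather}
(b+1)J(\chi',\chi,\ldots,\chi)\geq J(\chi')+bJ(\chi)-O(l^b),\label{eq:KT}\\
J(\chi)\geq-(b+1)!\,\tr\chi-O(l^b).\label{eq:lech}
\end{gather}
We may round the values to integers. For a large integer $C$, let $\mathcal L_\chi$
be the space of functions on $Y\times\mathbb G_m$ spanned by the $fy^a$ with
$\chi(f)\leq a\leq Cl$. Counting the nonzero roots of the resultant in $y$ shows
that the intersection index of $\mathcal L_{\chi_0},\ldots,\mathcal L_{\chi_b}$ is
$(b+1)Cl^{b+1}\vol(u)+J(\chi_0,\ldots,\chi_b)$. The Khovanskii--Teissier inequality
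gives \eqref{eq:KT} as $C\to\infty$. For fixed $C$, a $\Z^{b+1}$-valued flag
valuation takes $\dim\mathcal L_\chi$ values on $\mathcal L_\chi$, in a box of side
$O(l)$. Their convex hull has volume at least $\dim\mathcal L_\chi-O(l^b)$, and the
self-intersection index is at least $(b+1)!$ times this volume \cite{KK}. This is
\eqref{eq:lech}.

If $\chi$ is the restriction of the $l$th member of a fixed submultiplicative
sequence of norms on the $R_l$, with values $O(l)$ and at most $\Lambda l$, then
\eqref{eq:lech} is an equality up to $o(l^{b+1})$. Indeed, the corresponding spaces
$\mathcal L_l$ form a graded linear series, so $\dim\mathcal L_l/l^{b+1}$ converges
\cite{KK}, and $\mathcal L_\chi^j\subset\mathcal L_{jl}$ bounds the index from above.

\emph{Step 2: A subharmonic function.} For $c>0$ put
\[ H(\chi,\tau)=\sum_{z\in Z(\chi)}\max\big(\psi_\chi(z),\,cE(z,\tau)\big). \]
We show that $H(\chi_\tau,\tau)$ is subharmonic whenever $\tau\mapsto\chi_\tau$ is a
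harmonic map to $\B(R_{l-1})$.

Fix a basis. Let the weights of the variables in \eqref{eq:zeros}, and those in
$\psi_\chi$, vary independently, and call their vector $\xi$. The sum over the zeros
of a function $\max_j(\log|g_j|+\eta_j)$, with $g_j\in R$, is
$\log|\prod_z\sum_jy_jg_j(z)|$, where $\log|y_j|=\eta_j$. The product is a Laurent
polynomial, so this is convex in $(\xi,\eta)$. By lemma~\ref{lem:gauge}, on any
finite set of valuations $E$ is a limit of positive multiples of such functions.
Hence $H$ is convex in $\xi$. It is therefore jointly continuous.

Suppose that the coordinates of $\xi_0$ are linearly independent over $\Q$. Then
every nonzero Laurent polynomial is a unit of $\mathcal O$ on a small enough
neighborhood of $\xi_0$. Over the completed field at $\xi_0$, the algebra defined by
\eqref{eq:zeros} is a product of local algebras. Approximating their idempotents
and applying Newton's iteration, we obtain such a decomposition into free
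summands over $\mathcal O$, on a small neighborhood. The sum of $E$ over the zeros in
one summand is the energy of a representation as in lemma~\ref{lem:box}, and the
sum of $\psi_\chi$ is convex. At $\xi_0$, all zeros in one summand give the same
valuation. So $H$ is bounded below, with equality at $\xi_0$, by a sum of maxima of
functions that are subharmonic on each affine disc $(\xi(\tau),\tau)$. Consequently
$H$ satisfies the submean inequality on small affine discs centered over $\xi_0$.

Consider the local regularization
$\sup_{\tau'}\big(H(\xi,\tau')-|\tau-\tau'|^2/\epsilon\big)$. It is semiconvex, and it
has the same submean property at almost every point. So its Levi form, with $\xi$
regarded as the real part of a complex vector, is nonnegative almost everywhere,
and it is plurisubharmonic. Letting $\epsilon\to0$, so is $H$. This proves our
assertion wherever $\chi_\tau$ lies locally in an apartment.

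The remaining points form a closed countable set, which is removable. To see that
it is countable, recall that near a point of order one a harmonic map splits off a
Euclidean factor \cite[Theorem~6.3]{GS}, so we can use induction on the dimension
of the target. The points of higher order of a nonconstant map are isolated, being
common zeros of the holomorphic differentials given by the elementary symmetric
functions of the coordinates of $\partial\chi_\tau$.

\emph{Step 3: Boundary values.} Shrink the arcs slightly, keeping their total
harmonic measure above $1/2$. Choose gauges $\beta_\zeta\geq\sqrt{E(\cdot,\zeta)}$,
with coefficients Lipschitz in $\zeta\in\partial D$, equal to $\beta_i$ on $I_i$ and to
a large multiple of $u$ away from the arcs. Fix a small $\kappa>0$, such that in
particular $\kappa(\beta_\zeta^2+1)\leq1$ where $u\leq\Lambda+1$, and put
\[ \chi_\zeta(f)=\sup_{u(v)\leq\Lambda+1}
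\Big(\log|f|_v-l\max\big(\kappa(\beta_\zeta(v)^2+1),\,u(v)-\Lambda\big)\Big). \]
These norms are submultiplicative as $l$ varies, with values in
$[-\kappa l,\Lambda l]$.

If $u(v)>\Lambda+1$ and $f\in R_{l-1}$, then rescaling $v$ to the level $u=\Lambda+1$
gives
\[ \log|f|_v-\chi_\zeta(f)\leq l+(l-1)(u(v)-\Lambda-1)<l(u(v)-\Lambda). \]
So \eqref{eq:zeros} forces $u\leq\Lambda+1$ on $Z(\chi_\zeta)$. Now let
$u(v)\leq\Lambda+1$. A suitable power $f$ of a function attaining $\beta_\zeta(v)$ has
$\log|f|\leq2\kappa l\beta_\zeta(v)\beta_\zeta$, with equality up to $O(1)$ at $v$. For
small $\kappa$ it lies in $R_{l-1}$, and
$\chi_\zeta(f)\leq\kappa l(\beta_\zeta(v)^2-1)$. Hence
$\psi_{\chi_\zeta}(v)\geq\kappa l\beta_\zeta(v)^2$ for large $l$. With $c=\kappa l$, it
follows that $H(\chi_\zeta,\zeta)=J(\chi_\zeta)+c_0$.

\emph{Step 4: The contradiction.} Extend $\chi_\zeta$ harmonically, and let $\chi$ be
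the value at $\tau_0$. Let $V_0=\{f:\log|f|\leq2\kappa l\beta_0\}\subset R_{l-1}$, of
dimension $j\sim\vol(\beta_0)(2\kappa l)^b/b!$. Let $\chi'$ be the largest norm with
$\chi'\leq\chi$ and with $\chi'\leq\kappa l$ on $V_0$. As $2\beta_0-1\leq\beta_0^2$, we
have $\psi_{\chi'}\leq\max(\psi_\chi,\kappa lE(\cdot,\tau_0))$. By \eqref{eq:poisson} and
steps 2 and 3, $J(\chi',\chi,\ldots,\chi)$ is at most the average of $J(\chi_\zeta)$ for
harmonic measure. The function $\tr\chi_\tau$ is harmonic, so step~1 gives
\[ \tr\chi-\tr\chi'\leq o(l^{b+1}). \]

Let $m_j$ denote the sum of the $j$ smallest values of a norm on an orthogonal
basis. It is concave on $\B(R_{l-1})$. If $\zeta\in I_i$ and
$\chi_\zeta(f)\leq8\kappa l$, then rescaling valuations shows that
$\log|f|\leq10\kappa l(\beta_i+u/\Lambda)$. By \eqref{eq:small}, such $f$ form a space of
dimension at most $j/4$, so $m_j(\chi_\zeta)\geq5j\kappa l$. On the rest of the
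boundary, $m_j(\chi_\zeta)\geq-j\kappa l$. Hence $m_j(\chi)\geq2j\kappa l$, while
$m_j(\chi')\leq j\kappa l$. Since $\chi'\leq\chi$, we get
$\tr\chi-\tr\chi'\geq j\kappa l$, which has order $l^{b+1}$.
\end{proof}

\section{Invariant families of representations}\label{sec:families}

Fix a nontrivial irreducible representation $\G\to\SL_N$, to which eigenvalues will
refer. Let $n\geq3$, and let $\X\subset\operatorname{Hom}(F,\G)$ be closed, defined
over $\Bbbk$, and invariant under $\Aut(F)$ and conjugation. We call
$\rho\in\X(\Omega)$ \emph{generic} if it has dense image and is a generic point over
$\Bbbk$ of a component of $\X$. For $\gamma$ in a subgroup of finite index in $\Aut(F)$,
some automorphism of $\Omega$ over $\Bbbk$ then carries $\rho$ to $\rho\gamma$. We often
write $g$ for $\rho(g)$.

For $A\leq F$, let $H_A$ be the closure of $\rho(A)$. Let $L_A$ be the algebraic closure
of the field generated over $\Bbbk$ by the eigenvalues of elements of $\rho(A)$, and
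put $L=L_F$. Composita of fields will also be algebraically closed. For
$A=\langle x\rangle$ we write $H_x$ and $L_x$, and $T_x$ is the maximal torus of $H_x$.

Let $F=A*\langle z\rangle$, let $x\in A$ be primitive, and put $B=\langle x,z\rangle$.
Puncture $\Sigma$ at the cone points and at $n-3$ further rational points of the real
axis. We can identify $F$ with $\pi_1(\Sigma)$ so that $z=u_0$, the element $x=u_0u_1$
is a horizontal curve, and $A$ and $B$ are the groups of its two sides. Let
$L_\partial=L_{u_0}\cdots L_{u_n}$.

Two triangular lifts of a matrix differ by a product of Steinberg symbols
$\{\alpha,c\}$ in which $\alpha$ is an eigenvalue. This follows from the standard
conjugation formulas when the two frames differ by a triangular or a monomial
matrix, and in general by choosing a frame adapted to both flags. So
\[ w=w(\rho)=\tilde u_0\cdots\tilde u_n\in
K_2(\Omega)/\{L_\partial^\times,\Omega^\times\} \]
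is well defined. It is invariant under conjugation, and under pure braids, since
these conjugate the $u_i$ and preserve their product. We write $K_2$ additively, and
say that $w$ is \emph{defined over} an algebraically closed field containing
$L_\partial$ if it comes from $K_2$ of that field.

\begin{lemma}\label{lem:K2}
Let $\rho$ be generic. There is a smallest field $L_w$ over which $w$ is defined, and
$L_x\subset L_w\subset L$. Moreover $\td(L_wL_AL_B/L_AL_B)\leq\varepsilon$, where
$\varepsilon$ is the rank modulo $L_\partial^\times$ of the group generated by the
eigenvalues of $x$.
\end{lemma}

\begin{proof}
Suppose that a class is defined over $L_1$. Take a discrete valuation of a field
containing the finitely many elements involved, trivial on $L_\partial$ but not on
those from $L_1$. The class can be written $w_0+\{a,\varpi\}$, where $w_0$ is a sum of
symbols of units, $a$ is a unit, and all entries lie in $L_1$. Its tame symbol is a
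nonzero power of the residue $\bar a$, and its specialization is
\begin{equation}\label{eq:special}
\bar w_0+\{\bar a,c\}
\end{equation}
for some $c$. Here $\bar w_0$ and $\bar a$ are defined over a field $\bar L_1$ with
$\td\bar L_1<\td L_1$.

Let $L_w$ be a field of definition of least transcendence degree, and let $L_2$ be
any other. If $L_w\not\subset L_2$, choose a valuation trivial on $L_2$ but not on
$L_w$. Then $\bar a\in L_\partial$, and \eqref{eq:special} defines $w$ over a field of
smaller transcendence degree. So $L_w\subset L_2$. Since $\rho$ is irreducible, it is
conjugate to a representation over $L$, and $L_w\subset L$.

Let $\lambda$ be a cocharacter of $T_x$, and conjugate $B$ by $\lambda(t)$, with $t$ a new
variable. The result lies in the closure of the orbit of $\rho$ under the Dehn twist
about $x$, and specializes to $\rho$, so it is generic in the same component. Its
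class is $w+\{t,\chi\}$, up to the sign of $\lambda$, where $\chi=\prod\alpha_i^{\lambda_i}$
and the $\alpha_i$ are the eigenvalues of $x$. This class has a field of definition
$L_1$ with $\td L_1=\td L_w$. Suppose $\chi\notin L_\partial$. The tame symbol at $t=0$ is a
power of $\chi$, so this valuation is nontrivial on $L_1$, and $\bar a$ is a rational
power of $\chi$ modulo $L_\partial^\times$. Specializing, $w$ has the form
\eqref{eq:special}. By minimality, $L_w$ is the algebraic closure of $\bar L_1(c)$, and
so contains $\chi$. The form $\sum\lambda_i^2$ is positive definite, so as $\lambda$ varies
the $\chi$ generate a subgroup of finite index in the group generated by the
$\alpha_i$. Thus $L_x\subset L_w$.

Finally, in a suitable frame $\rho|_A$ is block triangular, with diagonal blocks over
$L_A$. The triangular lifts split the Steinberg extension over the unipotent radical
of the block triangular group, compatibly with conjugation. Hence
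$(\tilde u_2\cdots\tilde u_n)^{-1}$ is a triangular lift of $x$ times an element of
$K_2(L_A)$. The same holds for $\tilde u_0\tilde u_1$ and $L_B$. The two lifts of $x$ differ
by symbols $\{\alpha_i,c_i\}$, which by bilinearity can be collected into $\varepsilon$
symbols with first entries in $L_x$. This gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:rigid}
If $\rho$ is generic, then $L=L_wL_AL_B$.
\end{theorem}

\begin{proof}
Suppose not. Let $K$ be generated over $L_w$ by the coefficients of the characteristic
polynomials of all $\rho(g)$. Over a finite extension of $K$ we can write a conjugate of
$\rho$, together with an identity in the Steinberg group expressing
$\tilde u_0\cdots\tilde u_n$ as a product of symbols with first entries in $L_w$. Let $Y$
be an affine variety over $L_w$, with this function field, on which all the entries
are regular.

For $C=A$, $B$ or $F$, let $\beta_C=\max(0,\log|f|)$, where $f$ runs over the coefficients
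of the characteristic polynomials of the words of length at most $2N$ in fixed
generators of $C$. We will use Shirshov's height theorem: an algebra generated by
finitely many $N\times N$ matrices, in which these words have characteristic
polynomials over the ground ring, is spanned by words of bounded length. It shows
that $\vol(\beta_F)>0$, whereas our assumption gives $\vol(\beta_A+\beta_B)=0$. So
\[ \beta=\beta_A+\beta_B+\beta_F/T \]
has volume $O(1/T)$ as the integer $T$ tends to infinity.

A subgroup $\Gamma$ of finite index in $\SL_2(\Z)$ acts on $\Sigma$ by pure mapping classes
which preserve the component of $\rho$. For $\gamma\in\Gamma$, let $\beta^\gamma$ be the gauge
defined in the same way from $\rho\gamma$. A field automorphism carrying $\rho$ to
$\rho\gamma$ preserves $w$, and hence $L_w$ and $K$. Therefore
$\vol(\beta^\gamma)=\vol(\beta)$, and the eigenvalues of $\rho\gamma(x)$ lie in $L_w$.

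Remove from the upper half-plane the $\Gamma$-translates of
$\{\operatorname{Im}\tau>T^2\}$. The quotient by $\Gamma$ has finite area, so Brownian motion
from $i$ almost surely meets one of these horoballs. Intersecting the complement with
a large disc, we obtain a domain $D$ in whose boundary finitely many horocyclic arcs
have harmonic measure more than $1/2$ from $i$.

Spread out $Y$ over a finitely generated subring of $L_w$, and reduce at a general closed
point. This preserves the finitely many volumes concerned. The constant field is now
finite, so the symbols vanish after we adjoin roots of their second entries. Such an
extension multiplies all volumes by the same degree, and makes $\rho$ liftable. We claim
that, with positive constants $c$ and $C$ depending only on $N$ and $\Sigma$,
\[ E(\cdot,i)\geq c^2\beta_F^2,\qquad
E(\cdot,\tau)\leq C^2\beta^2\quad\text{when }\operatorname{Im}\tau=T^2. \]
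The same upper bound, with $\beta^\gamma$, then holds on the other horocycles, and for
large $T$ this contradicts proposition~\ref{prop:volume}.

For the lower bound, represent each of the finitely many words by an immersed annulus.
A test map $f$ takes one of its loops to a path of length $O(\sqrt{E_i(f)})$, and this
bounds the logarithms of the eigenvalues.

For the upper bound, fix $v$ and a norm $y$. The maximum of $y\circ g-|g|\beta_F(v)$ over
positive words $g$ is attained on words of bounded length, by Shirshov's theorem. It is
a norm $y_F$ which the generators of $F$ move by $O(\beta_F)$. The same construction,
applied to $y_F$, gives norms $y_A$ and $y_B$ within $O(\beta_F)$ of $y_F$, which the
generators of $A$ and $B$ move by $O(\beta_A)$ and $O(\beta_B)$. If $g\in A$ is $x$ or one of
the $u_i$, its eigenvalues are constants, so $\max_{0\leq j<N}y_A\circ g^j$ is fixed by $g$,
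and lies within $O(\beta_A)$ of $y_A$. The same holds for $B$. The surface consists of two
ends of fixed shape, joined by a cylinder of modulus comparable to $T^2$. Map the ends
with energy $O(\beta_A^2+\beta_B^2)$, using these fixed norms near the punctures and along
$x$. Map the cylinder to the geodesic between the two norms fixed by $x$. This costs
$O(\beta_F^2/T^2)$.
\end{proof}

\section{Free factors}\label{sec:factors}

We continue with a generic $\rho$. Let $U_A$ be the unipotent radical of $H_A$, and put
$S_A=H_A^0/U_A$. Let $\Xi_A$ be the character group of $H_A$ tensored with $\Q$, and let
$z_A$ be its dimension, which is also that of the center of $H_A/U_A$. For $x\in A$ put
$\delta_A=\dim S_A-\dim C_{S_A}(x)$.

Let $\Omega_A$ be the algebraic closure of the field of definition of $\rho|_A$, and let
$X_A$ be the locus of $\rho$ over $\Omega_A$. Any irreducible subvariety of $\X$ through
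$\rho$, on which the restriction to $A$ is constant, lies in $X_A$, and its generic point
is generic in $X_A$. If $F=A*\langle z\rangle$, then $\X$ is invariant under
$z\mapsto hzh'$ for $h,h'\in H_A$, since these are limits of sequences of Nielsen moves.
So $X_A$ is invariant under $H_A^0$ acting on either side of $z$.

\begin{lemma}\label{lem:characters}
If $x$ is primitive in a free factor $A$, then $\Xi_A\to\Xi_x$ is injective.
\end{lemma}

\begin{proof}
Suppose that a character of infinite order takes $x$ to a root of unity. Applying field
automorphisms, we find that for each $\gamma$ in a subgroup of finite index in $\Aut(A)$,
some character of $H_A$ of the same length takes $\gamma x$ to a root of unity. Here length
is measured on a maximal torus by the form $\sum\lambda_i^2$. There are finitely many such
characters, so the $\gamma x$ lie in finitely many hyperplanes of $H_1(A;\Q)$. This is
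impossible.
\end{proof}

\begin{lemma}\label{lem:count}
Let $F=A*\langle z\rangle$, let $x\in A$ be primitive, and let $B=\langle x,z\rangle$. Then
$\delta_A\leq\delta_B$. If equality holds, then $S_B$ is generated by $[S_B,z]$ and the image
of $T_z$.
\end{lemma}

\begin{proof}
Regard $\Xi_A$ and $\Xi_B$ as subspaces of $\Xi_x$, and put $t=\dim\Xi_x$ and
$m=\dim(\Xi_A\cap\Xi_B)$. We will prove that
\begin{equation}\label{eq:count}
\delta_A+t-z_A+m\ \leq\ \td(L/L_A)\ \leq\ \delta_B+t-z_A+m .
\end{equation}

The value at $x$ of a character of $H_A$ or $H_B$ lies in $L_\partial$, since $x$ is a product
of peripheral elements on either side. So lemma~\ref{lem:K2} and
theorem~\ref{thm:rigid} give $\td(L/L_AL_B)\leq t-z_A-z_B+m$. Next, replace $\rho|_B$ by its
semisimplification. The closure of its image has identity component isogenous to $S_B$.
Being completely reducible, it is conjugate to a group defined over $\Bbbk$ \cite{Mar}. In
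such a group, the elements with a given characteristic polynomial form finitely many
classes \cite{Sp}, so we may take $x$ to be defined over $L_x$. The characteristic
polynomials on $B$ then depend only on the $C_{S_B}(x)$-orbit of $z$, which has dimension
$\dim C_{S_B}(x)-z_B$. Hence $\td(L_B/L_x)\leq\delta_B+z_B$, and the upper bound follows.

If this last estimate is an equality, then the class of $z$ is generic in its coset of
$S_B$. In that case $z$ centralizes no simple factor, so $S_B/[S_B,z]$ is a torus, and a
power of $z$ is generic in this torus. Thus \eqref{eq:count} implies both assertions.

For the lower bound, let $D$ be the group of pairs $(h,h')\in H_A^0\times H_A^0$ for which
$hzh'^{-1}=c^{-1}zc$ with $c\in C_\G(H_A)$. Only finitely many conjugacy classes of dense
representations share their characteristic polynomials. So
\[ \td(L/L_A)\geq2\dim H_A-\dim D\geq2\dim S_A-\dim\bar D, \]
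where a bar denotes the image in $S_A\times S_A$. Let $D_1$ be the identity component of the
subgroup of $D$ on which $\chi(h)=\chi(h')$ for all characters $\chi$ of $H_A$.

A multiple of any cocharacter $(\lambda,\lambda')$ of $D_1$ has $\lambda+\nu$ conjugate to
$\lambda'+\nu$, for some cocharacter $\nu$ of $C_\G(H_A)$. Pairing with $\nu$ is given by a
character of $H_A$, a product of determinants on the weight spaces of $\nu$. So $\lambda$
and $\lambda'$ have the same length. It follows that the identity components $N_1$ and $N_2$
of the intersections of $\bar D_1$ with the two factors are unipotent. The $i$th projection
$P_i$ of $\bar D_1$ normalizes $N_i$. By the Borel--Tits theorem it lies in a parabolic
subgroup whose unipotent radical contains $N_i$, so $\dim P_i+\dim N_i\leq\dim S_A$. Adding
these two inequalities gives $\dim\bar D_1\leq\dim S_A$. It remains to show that
\begin{equation}\label{eq:slack}
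\dim D/D_1\leq z_A-m+\dim C_{S_A}(x)-t .
\end{equation}

Let $\chi$ be a sufficiently divisible character of $H_B$. By lemma~\ref{lem:characters} it
is determined by its value at $x$. So $\chi(z)$ is fixed by all field automorphisms fixing
$\Omega_A$ and $z$, and is the value of a rational function $f$ on $X_A$. Both $f^{\pm1}$ are
products of eigenvalues of $z$, so $f(hzh'^{-1})$ is a unit on the normal variety
$H_A^0\times H_A^0$. By Rosenlicht's theorem on units, it equals
$f(z)\psi(h)\psi'(h')^{-1}$ for characters $\psi$ and $\psi'$ of $H_A^0$.

On conjugates of $z$ the function $f$ takes finitely many values. Hence $\psi=\psi'$, and
$\psi(h)=\psi(h')$ on $D^0$. Similarly $\chi(x)f$ is a product of eigenvalues of $xz$, and
$x(x^{-1}hx)zh^{-1}$ is conjugate to $xz$, so $\psi$ is invariant under $x$. Finally
$f(x^jz)=\chi(x^j)f(z)$ when $x^j\in H_A^0$, so $\psi=\chi$ on $T_x$.

For $\chi\in\Xi_A\cap\Xi_B$, the difference between $\psi$ and the corresponding element of
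$\Xi_A$ is therefore an $x$-invariant rational character of $S_A$ which is trivial on
$T_x$. These form a space of dimension at most $\dim C_{S_A}(x)-t$. Whenever the difference
is zero, the element of $\Xi_A$ takes equal values on $h$ and $h'$ throughout $D^0$. This
proves \eqref{eq:slack}.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $W\subset A$ be free factors, with $W$ of rank at least $2$ and $A$ of rank $n-1$. Then
$H_W^0\to S_A$ is surjective.
\end{proposition}

\begin{proof}
Let $x,z$ be part of a basis of $A$, and put $B=\langle x,z\rangle$. Write $S=S_A$, and let $H$
be the image of $H_B^0$ in $S$. Since $S_B$ is a quotient of $H$, the $H$-class of $x$ has
dimension between $\delta_B$ and $\delta_A$. Extend the basis to $F$ by $y$, and let $A'$ be
generated by the basis elements other than $z$. By lemma~\ref{lem:count},
\[ \delta_{A'}\leq\delta_B\leq\delta_A\leq
\delta_{\langle x,y\rangle}\leq\delta_{A'} . \]
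So the $H$-class of $x$ is dense in its $S$-class, and $H\supset[S,x]$.

Let $M_x$ be generated by $[S,x]$ and the image of $T_x$. It is a connected normal subgroup
of $S$, contained in $H$, and by symmetry so is $M_z$. By the equality case of
lemma~\ref{lem:count}, both map onto $S_B$. Hence $H/M_x$ and $H/M_z$ are unipotent, and
$M_x=M_z$. Thus all members of the basis of $A$ give the same group $M$, and they all
centralize $S/M$. So $S/M$ is a torus, each of whose characters has a multiple that extends
to $H_A$. These are trivial on $T_x$, and lemma~\ref{lem:characters} gives $M=S$. Taking $x$
and $z$ in a basis of $W$ finishes the proof.
\end{proof}

We next describe a way to deform one generator. For a cocharacter $\lambda$ of $\G$, let
$\sigma_s$ be conjugation by $\lambda(s)$. Let $U=U(\lambda)$ consist of the $g$ with
$\sigma_s(g)\to1$ as $s\to0$, and let $P=P(\lambda)$ be the parabolic subgroup of those $g$ for
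which $\sigma_s(g)$ has a limit as $s\to\infty$. The set $UP$ is open. By
\cite[\S2.1]{CGP}, if $H$ is a closed subgroup normalized by $\lambda$, then
\begin{equation}\label{eq:cell}
H\cap UP=(H\cap U)(H\cap P).
\end{equation}
This is all of $H$ when $H$ is connected and solvable, and the formation of $H\cap U$
commutes with surjections.

Let $\lambda'$ be conjugate to $\lambda$. If $gP(\lambda')g^{-1}=uPu^{-1}$ with $u\in U$, write
$u=u(g)$ and put
\[ D_s(g)=\sigma_s(u)\,u^{-1}g . \]
Note that $u(vg)=v\,u(g)$ for $v\in U$. We call $(\lambda,\lambda')$ \emph{admissible} for $g$ if
$g\lambda'g^{-1}=a\lambda a^{-1}$ with $a$ and $a^{-1}$ in $UP$. This is an open condition on $g$.
It implies that $a\lambda(s)a^{-1}P\to u(g)P$ as $s\to0$. So by \eqref{eq:cell}, $u(g)$ lies in
every closed subgroup containing $g$, $\lambda$ and $\lambda'$.

From now on $n\geq4$. Let $F=W*\langle y,z\rangle$ and $A=W*\langle y\rangle$. By
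proposition~\ref{prop:stable}, a maximal torus of $H_W$ is maximal in $H_A$, and $H_W^0$ and
$H_A^0$ have the same conjugacy classes of cocharacters. So $y$ permutes these classes.
Suppose that $\lambda$ and $\lambda'$ are cocharacters of $H_W$ over $\Omega_W$, and that
$y\lambda'y^{-1}=a\lambda a^{-1}$ with $a\in H_A^0$. For general $h\in H_W^0$, the element $ha$ has
general image in $S_A$, so $(ha)^{\pm1}\in UP$. The pair is thus admissible for $hy$, and
therefore for the generic element $y$. The same applies to $z$.

Fix a basis of $F$. For a member $z$, with complementary factor $A$, let $\mathcal S_z$ be the
closure of the set of representations obtained from generic $\rho$ by replacing $z$ with
$D_s(z)$. Here $s$ is arbitrary, and $(\lambda,\lambda')$ is any pair of cocharacters of $H_A$,
defined over $\Omega_A$ and admissible for $z$.

\begin{lemma}\label{lem:whitehead}
The set $\mathcal S_z$ does not depend on $z$. It is invariant under multiplying any basis
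element by another, on either side.
\end{lemma}

\begin{proof}
If we conjugate $\lambda$ by $h$ and $\lambda'$ by $h'$, and replace $z$ by $hzh'^{-1}$, then $D_s(z)$
is replaced by $hD_s(z)h'^{-1}$. So $\mathcal S_z$ is invariant under the moves that change $z$,
and it is enough to prove that $\mathcal S_z\subset\mathcal S_y$.

Let $W$ be generated by the basis elements other than $y$ and $z$. Suppose first that $\lambda$
and $\lambda'$ lie in $H_W$ and are defined over $\Omega_W$. Choose $\lambda''$ there so that
$(\lambda,\lambda'')$ is admissible for $y$. On the open subset of $X_W$ where $a=u(y)$ and $b=u(z)$
are defined, consider the maps
\[ z\mapsto\sigma_s(a)^{\pm1}z,\qquad y\mapsto\sigma_s(b)^{\pm1}y . \]
At the generic point $a\in H_A$, and similarly for $b$, so the images lie in $\X$. The maps are
the identity at $s=0$, so they are automorphisms of this open subset of $X_W$. Two of them
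carry $(a,b)$ to $(\sigma_{1/s}(b)^{-1},\sigma_s(a)b)$, and two more, with a parameter $s'$, carry
this to
\[ \big(\sigma_{ss'}(a)\,\sigma_{s'}(b)\,\sigma_{1/s}(b)^{-1},\
\sigma_{1/(ss')}(b)\big). \]
Let $s'\to0$ with $ss'$ fixed. In the limit, we find that
$(y,z)\mapsto(D_s(y),D_{1/s}(z))$ preserves $X_W$ for all $s\neq0$. So for generic $s$ there is a
generic point $(y',z')$ of $X_W$ with
\[ (y,D_s(z))=(D_s(y'),z'). \]
Here $y$ lies in the closed subgroup generated by $W$ and $y'$. Therefore $(y',hz'h'^{-1})\in X_W$
for all $h,h'\in H_A^0$, and $(y,hD_s(z)h'^{-1})\in\mathcal S_y$.

In general, $\lambda$ and $\lambda'$ can each be conjugated into a fixed maximal torus of $H_W$ by an
element of $H_A^0(\Omega_A)$. The first sentence of the proof then reduces us to the case just
treated.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:algebraic}]
Let $\X$ be the set of representations with $\rho(A)\times\rho(A)\subset\N$ for all free factors
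$A$ of rank $n-1$. Suppose that it has a point with dense image. A generic point $\rho$ of a
component through that point also has dense image. Indeed, the pairs lying in proper
subgroups of a given bounded degree are contained in a proper closed subset of $\G\times\G$
defined over $\Bbbk$, since a generic pair generates a dense subgroup.

At every point of $\mathcal S_z$, the factor complementary to $z$ satisfies the condition that
defines $\X$. The moves in lemma~\ref{lem:whitehead} generate a group that is transitive on the
free factors of rank $n-1$. So $\mathcal S_z\subset\X$.

Write $F=W*\langle y,z\rangle$, $A=W*\langle y\rangle$ and $A'=W*\langle z\rangle$. Take $x\in W$ primitive,
and let $B=\langle x,z\rangle$. Suppose first that $H_W$ contains no nontrivial torus. By
proposition~\ref{prop:stable}, neither does $H_A$ or $H_{A'}$. Then lemma~\ref{lem:K2} and
theorem~\ref{thm:rigid} give $L=\Bbbk$. In positive characteristic, this makes $\rho(F)$ finite. In
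characteristic zero, $\rho$ extends from the inner automorphisms to a projective representation
of a subgroup of finite index in $\Aut(F)$. Inducing its adjoint representation contradicts
Hanany's theorem \cite[Theorem~1.2]{Ha} that, for $n\geq3$, the inner automorphisms have virtually
unipotent image in every finite-dimensional complex representation of $\Aut(F_n)$.

So $H_W$ has nontrivial cocharacters. Let $\lambda$ and $\lambda'$ be two of them, defined over
$\Omega_W$, whose classes correspond under $z$. The pair is admissible, and $u(z)\in H_{A'}\cap U$. By
proposition~\ref{prop:stable}, $u(z)=hv$ with $h\in H_W\cap U$ and $v\in U_{A'}$. Replace $z$ by
\[ z_s=hD_s(h^{-1}z)=h\,\sigma_s(v)\,v^{-1}h^{-1}z,\qquad s\in\mathbb A^1 . \]
Since $\mathcal S_z\subset\X$, this defines a polynomial family $\rho_s$ in $\X$. It has $\rho_1=\rho$, so
$\rho_s$ is generic for transcendental $s$. As $z_s\in U_{A'}z$, the eigenvalues on $A$ and on $B$ do
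not depend on $s$.

Let $\Omega_1$ be an algebraically closed field over which the family is defined. The peripheral
elements can be triangularized over the Euclidean ring $\Omega_1[s]$, and
$K_2(\Omega_1[s])=K_2(\Omega_1)$. So $w(\rho_s)$ is defined over $\Omega_1$. By theorem~\ref{thm:rigid},
all characteristic polynomials of $\rho_s$ are independent of $s$. Hence $\rho_0$ is conjugate to
$\rho$ by a matrix $c$ which normalizes $\G$ and centralizes $H_A$. In particular $c$ commutes with
$\lambda$, $\lambda'$ and $h$. Since $u(z_0)=h$, we conclude that $u(z)=h\in H_W^0$.

Fix a $\G$-conjugacy class of cocharacters. It contains finitely many $H_W^0$-classes of
cocharacters $\lambda$ of $H_W$, and for each of these we consider the closure of the $H_W^0$-orbit of
$P(\lambda)$ in the flag variety. We have shown that $z$ maps the closure for $\lambda'$ into the
closure for $\lambda$. Since $z$ permutes the classes, it permutes these closures. So do $y$ and the
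elements of $W$. As $\G$ is connected and $\rho(F)$ is dense, each closure is $\G$-invariant, and is
the whole flag variety. By \eqref{eq:cell}, $H_W$ contains $U(\lambda)$ for each of its cocharacters.
But $U(\lambda)$ and $U(-\lambda)$ generate $\G$ when $\lambda$ is nontrivial. So $H_W=\G$, contrary to the
definition of~$\X$.
\end{proof}

\section{Actions of finite simple groups}\label{sec:finite}

Apart from finitely many, the simple groups of Lie type are the groups $(\G^\Phi)'$, where $\Phi$ is
a Frobenius map, including those of Suzuki and Ree type. We need three facts about them.
\begin{enumerate}
\item For each root system there is a bound such that a finite subgroup of $\G$, contained in no
proper algebraic subgroup of degree below the bound, lies between $(\G^\Phi)'$ and $\G^\Phi$ for some
$\Phi$. Conversely, given any bound, a sufficiently large group $(\G^\Phi)'$ lies in no proper
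algebraic subgroup of degree below it. Both statements are uniform in the characteristic
\cite{LP}.
\item A Frobenius map that fixes the simple group $(\G^\Phi)'$ pointwise is a power of $\Phi$
\cite[\S2.5]{GLS}; see also \cite[\S2]{AG}.
\item For any nontrivial elements $g_1,g_2$ of a nonabelian finite simple group $G$, there is an $h$
with $\langle g_1,h\rangle=\langle g_2,h\rangle=G$ \cite{BGK}.
\end{enumerate}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Call a generating vector \emph{redundant} if it is Nielsen equivalent to one with an entry $1$. By
(3) and the argument of Evans \cite[Lemma~2.8]{Ev}, all redundant generating $n$-vectors are
equivalent: each can be moved to some $(g_i,h,1,\ldots,1)$, and these are joined through
$(g_1,h,g_2,1,\ldots,1)$. By \cite{AG}, only finitely many $n$ need be considered for each $r$. So if
the theorem fails, there is a sequence of groups $G$ of one type, with orders tending to infinity,
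and generating vectors $(x_1,\ldots,x_n)$ of one length $n\geq4$ that are not redundant.

Take an ultraproduct. By (1) we obtain a dense representation $F_n\to\G(\Omega)$. As noted above, the
pairs lying in proper subgroups of bounded degree are contained in a set $\N$ as in
theorem~\ref{thm:algebraic}. Apply that theorem with bounds that tend slowly to infinity along the
sequence. After Nielsen moves in each $G$, we may assume that $x_1,\ldots,x_{n-1}$ generate a dense
subgroup in the ultraproduct.

The ultraproduct of the finite groups $\langle x_1,\ldots,x_{n-1}\rangle$ is then dense, so it contains
elements that are generic over any given countable field. Multiplying $x_n$ by one of them, we make
$x_n$ generic over the other entries. Now $x_2,\ldots,x_n$ generate a dense subgroup, since they
specialize to $x_2,\ldots,x_{n-1},x_1$. So we can also make $x_1$ generic over the other entries.
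After renumbering, $x_1$ and $x_2$ generate a dense subgroup.

Return to a single $G$ in the sequence. By (1), for almost all choices, $\langle x_1,x_2\rangle$ lies
between $(\G^\Phi)'$ and $\G^\Phi$, where the field parameter $q$ of $\Phi$ is as large as we wish. By (1)
and (2), every larger subgroup of $G$ corresponds in the same way to a power of $\Phi$. Let $G$
correspond to $\Phi^m$, and $\Delta=\langle x_1,\ldots,x_{n-1}\rangle$ to $\Phi^j$, where $j$ divides $m$.

For a prime $\ell$ dividing $m$, consider the $h\in\Delta$ for which $x_nh$ is fixed by $\Phi^{m/\ell}$. If
$j$ divides $m/\ell$, there are none, since $\Delta$ and $x_n$ generate $G$. Otherwise $\ell$ divides $j$,
and they form at most one coset of $\Delta\cap\G^{\Phi^{j/\ell}}$, which is a proportion $O(q^{-j/2})$ of
$\Delta$. There are at most $j$ such primes. So for large $q$ we can choose $h$ such that $x_nh$ is fixed
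by none of the $\Phi^{m/\ell}$. Then $\langle x_1,x_2,x_nh\rangle=G$. Since $n\geq4$, we can now replace $x_3$
by $1$, a contradiction.
\end{proof}

\section{Questions}\label{sec:questions}

Theorem~\ref{thm:main} falls short of Wiegold's conjecture in two respects.

\medskip\noindent\emph{Question 1:} Does theorem~\ref{thm:algebraic} hold for $n=3$ in every
characteristic?\medskip

Everything up to proposition~\ref{prop:stable} is valid for $n=3$. The fourth generator is needed for
lemma~\ref{lem:whitehead} and the argument after it, where a maximal torus must stay fixed while two
generators move.

\medskip\noindent\emph{Question 2:} Can one give an explicit $C(r)$? Is there a field size, independent
of the rank, above which the conclusion of theorem~\ref{thm:main} holds?

\end{document}
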